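# ON THE SPECTRAL DECOMPOSITIONS OF NON-SELFADJOINT ELLIPTIC OPERATORS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the decompositions of $L^2$ into invariant subspaces of an elliptic operator with complex principal symbol. On a connected closed manifold of dimension at least two, we prove that for an open dense set of smooth principal symbols, and for all lower order terms, every bounded idempotent commuting with the operator has finite rank or finite corank, bounded in terms of its norm. Such an operator is not a direct sum of two infinite-dimensional parts, and no ordering or grouping makes all its eigenfunction expansions converge. The second conclusion needs only a condition on iterated Poisson brackets in one cone of phase space. We use it to determine exactly which weighted Laplacians, homogeneous anharmonic oscillators and elliptic quadratic operators have a basis with parentheses. The main tool is a substitute for Fuglede's theorem, derived from the holomorphic extension of CR functions on nilpotent groups.

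## 1. Introduction

### 1.1. Some facts about expansions in root vectors

For a normal operator with compact resolvent, every set of eigenvalues has an orthogonal spectral projection, and every vector is the sum of its eigenfunction expansion. For a non-normal operator, the projections attached to single eigenvalues may be very large. The classical remedy is to collect the eigenvalues into groups, in the hope that the large projections cancel within each group.

Let $P$ be an operator with compact resolvent on a Hilbert space $\mathcal H$. A bounded operator is said to *commute with* $P$ if it commutes with the resolvent.

**Definition 1.1.1.** The operator $P$ has a *basis with parentheses* if there are finite-dimensional $P$-invariant subspaces $L_1,L_2,\dots$ of its domain such that every $f\in\mathcal H$ has a unique convergent expansion $f=\sum f_j$ with $f_j\in L_j$. It is *indecomposable* if every bounded idempotent commuting with $P$ has finite rank or finite corank.

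The spaces $L_j$ are spanned by root vectors, and neither their order nor their dimensions are restricted. A Schauder basis of eigenvectors is the case $\dim L_j=1$. By Banach's theorem, the partial sums of a basis with parentheses are finite rank idempotents $\Pi_N$, commuting with $P$, such that
$$\sup_N\|\Pi_N\|<\infty,\qquad \Pi_N\to I\ \text{ strongly}.\tag{1.1.1}$$
Indecomposability is a version of strong irreducibility [JW] that allows for the Riesz projections of finite sets of eigenvalues.

Let $P$ be elliptic of order $m$ on a closed manifold of dimension $n$. If $P$ differs from a selfadjoint operator by a term of order at most $m-n$, it has a basis with parentheses. If its principal symbol takes values in a sector of opening less than $\min(2\pi,\pi m/n)$, its root vectors are complete and the expansions are summable by the Abel–Lidskii method. See [Ag] and [Ma] for these results and their history.

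### 1.2. Elliptic operators far from selfadjoint ones

When the argument of the principal symbol is not constant, the known negative results concern special operators. Agranovich and Markus [AM] gave an elliptic operator whose eigenfunctions are complete but are not a basis. For one-dimensional anharmonic oscillators, the growth of individual spectral projections was established by Davies [D1], Davies and Kuijlaars [DK], Henry [He] and, most recently, Mityagin and Siegl [MS]; see also [KSTV]. Viola [Vi] studied this growth for quadratic operators in any dimension. Davies [D2, §5] expected the basis property to fail for most operators in a class of ordinary differential systems.

The general tool in higher dimension is the construction of quasimodes from a non-vanishing Poisson bracket [DSZ]. However, neither large individual projections nor a large resolvent rules out a basis with parentheses (see Example 1 below). To our knowledge, the following questions were open in dimension $n\geq2$.

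- Can the expansions of a typical elliptic operator with complex principal symbol be made to converge by reordering and grouping?
- Can such an operator at least be split into two infinite-dimensional parts?
- In the standard families of examples, exactly which operators have a basis with parentheses?

We answer the first two questions in the negative, and the third for three families. We assume neither analyticity of the coefficients nor any information about the eigenvalues.

### 1.3. Fuglede's theorem and iterated commutators

By Fuglede's theorem [Fu], an operator commuting with a normal operator $A+iB$ commutes with $A$ and $B$. We take for $A+iB$ a fractional power of $P$ of order slightly less than one. All sufficiently long commutators of $A$ and $B$ are then bounded. Thus $A$ and $B$ generate an approximate unitary representation of a free nilpotent group, in the spirit of Rothschild and Stein [RS].

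If $\Pi$ commutes with $P$, its orbit under this group is approximately a CR function. Using Tumanov's extension theorem and compensated compactness, we average this orbit in an almost multiplicative way. This turns an idempotent $\Pi$ into an *orthogonal* projection with bounded commutators with both $A$ and $B$.

We study that projection by two known methods: Beals' characterization of pseudodifferential operators, and a positive commutator estimate modelled on radial estimates [Me]. The second is combined with a trace identity familiar from the theory of the Hall conductance [ASS].

## 2. Statement of the results

### 2.1. Notations and preliminary facts

We work in two settings.

**(M)** $P$ is a scalar differential operator of order $m\geq1$, with smooth complex coefficients, on a closed manifold $M$ of dimension $n$. We set $\mathcal H=L^2(M)$, $\mathcal D=C^\infty(M)$ and $\mathbb X=T^*M\setminus0$, with the usual dilations.

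**(R)** $P=-\Delta+V$ on $\mathbb R^n$, where $V$ is a polynomial of degree $d\ge2$ with leading homogeneous part $V_d$. We also allow the Weyl quantization $P=q^w$ of a complex quadratic form, in which case $d=2$. We set $\mathcal H=L^2(\mathbb R^n)$, $\mathcal D=\mathcal S(\mathbb R^n)$ and $\mathbb X=\mathbb R^{2n}\setminus0$. Homogeneity refers to the dilations $(\tau^\kappa x,\tau^{1-\kappa}\xi)$, where $\kappa=2/(d+2)$. The principal symbol is $|\xi|^2+V_d(x)$, or $q$, and has degree $m=d\kappa\geq 1$.

Throughout, the principal symbol $p$ satisfies Agmon's condition
$$p(\mathbb X)\cap(-\infty,0]=\emptyset.\tag{2.1.1}$$
We put $\lambda=|p|^{1/m}$ and $\Sigma=\{\lambda=1\}$, which is compact.

In case (M), $\Psi^s$ is the usual class $\Psi^s_{1,0}$, and $\gamma=1$. In case (R), $\Psi^s$ is defined by the symbol estimates
$$|\partial_x^\alpha\partial_\xi^\beta a|\le C_{\alpha\beta}(1+\lambda)^{s-\kappa|\alpha|-(1-\kappa)|\beta|},$$
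and $\gamma=\kappa$. The associated Sobolev spaces are denoted by $H^s$. We write $\Psi_h^s$ for the operators having, modulo $\Psi^{s-\gamma}$, a homogeneous principal symbol of degree $s$. We use the following standard facts.

**(P1)** Principal symbols multiply, and $[\Psi^s,\Psi^{s'}]\subset\Psi^{s+s'-1}$. The principal symbol of $i[F,G]$ is $\{f,g\}=H_fg$. If $R\in\Psi_h^{2s}$ has non-negative principal symbol, then $\operatorname{Re}(Ru,u)\geq-C\|u\|_{H^{s-\gamma/2}}^2$ [Hö, Ch. 18].

**(P2)** A symmetric $D\in\Psi^1$ is essentially selfadjoint on $\mathcal D$. The operator $e^{iD}$ is bounded on every $H^s$, uniformly for $D$ in a bounded subset of $\Psi^1$. This is the usual energy estimate.

**(P3)** Let $W\in\Psi_h^\mu$, $\mu\geq1$, have a principal symbol $w$ satisfying (2.1.1). Then $W$, with domain $H^\mu$, has compact resolvent, and $\|(W+\tau)^{-1}\|=O(1/\tau)$ as $\tau\to+\infty$. If the spectrum of $W$ avoids $(-\infty,0]$, then $W^\alpha\in\Psi_h^{\alpha\mu}$ for all real $\alpha$, with principal symbol $w^\alpha$ [Se], [Ro], [BN].

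**(P4)** Let $Q_1,\dots,Q_l\in\Psi_h^0$ be selfadjoint, with principal symbols $y=(y_1,\dots,y_l)$. For real $F\in C_c^\infty(\mathbb R^l)$, the operator
$$F(Q)=(2\pi)^{-l}\int\hat F(\tau)e^{i\tau\cdot Q}\,d\tau$$
is selfadjoint, belongs to $\Psi_h^0$ and has principal symbol $F(y)$. As in [Ta, Ch. XII], this follows by solving the transport equations for $e^{i\tau\cdot Q}$, which give bounds polynomial in $\tau$.

Let $p_1=\operatorname{Re}p$ and $p_2=\operatorname{Im}p$. For $I=(i_1,\dots,i_j)\in\{1,2\}^j$, set
$$p_I=H_{p_{i_1}}\cdots H_{p_{i_{j-1}}}p_{i_j},\qquad \mathbf p_k=(p_I)_{|I|\le k}.$$
The real span $\mathfrak g$ of the $p_I$ is the Lie algebra generated by $p_1$ and $p_2$.

A *bracket function of level* $k$ is a real function $F\circ\mathbf p_k$, with $F$ smooth near $\mathbf p_k(\mathbb X)$. The Poisson bracket of two bracket functions is a bracket function. The homogeneous ones of level $k$ and degree $\nu$ are exactly the functions
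$$\lambda^\nu F(y),\qquad y=(\lambda^{-\deg p_I}p_I)_{|I|\le k},\quad F\in C_c^\infty.\tag{2.1.2}$$

### 2.2. Statement of the main results

#### 2.2.1. Case of a generic operator

In the setting (M), consider the condition

**(G)** For some $k$, the restriction of $\mathbf p_k$ to $\Sigma$ is an embedding.

**Theorem 2.2.1.** *Let $M$ be connected, of dimension $n\geq2$, and let $m\geq2$ be even.*

*(i) If $p$ satisfies (G), then for every $C_0$ there is $N_0$ such that every idempotent $\Pi$ commuting with $P$, with $\|\Pi\|\le C_0$, satisfies*
$$\min\big(\operatorname{rank}\Pi,\ \operatorname{rank}(I-\Pi)\big)\le N_0.$$
*In particular, $P$ is indecomposable and has no basis with parentheses.*

*(ii) Among the principal symbols of order $m$ satisfying (2.1.1), those satisfying (G) form an open dense set in the $C^\infty$ topology.*

Suppose, for example, that the root vectors are complete, and divide the eigenvalues into two infinite sets in any way. Under (G), the angle between the two closed spans of root vectors is zero.

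#### 2.2.2. Case of an operator with an escape cone

Symmetries can destroy (G) and make $P$ decomposable. To exclude a basis with parentheses, much less than (G) is needed.

**(E)** There are homogeneous bracket functions $\phi$, of degree $0$, and $\rho$, of positive degree, with the following properties.

- The function $\phi$ is positive somewhere, and $\rho>0$ on $\{\phi\geq0\}$.
- For every $X$ with $\phi(X)\geq0$, there is $a\in\mathfrak g$ such that $H_a\rho(X)>0$ and, if $\phi(X)=0$, also $H_a\phi(X)>0$.

Nothing is required outside the cone $\{\phi\geq0\}$.

**Theorem 2.2.2.** *In either setting, if (E) holds, then no sequence of finite rank idempotents commuting with $P$ converges strongly to $I$. In particular, $P$ has no basis with parentheses.*

#### 2.2.3. Three families of operators

**Theorem 2.2.3.**

*(a) Let $M$ be a connected closed Riemannian manifold, and let $w:M\to\mathbb C\setminus(-\infty,0]$ be smooth. Each of the operators $-w\Delta$ and $-\operatorname{div}(w\nabla)$ has a basis with parentheses if and only if $\arg w$ is constant.*

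*(b) Let $n\geq2$, and let $V$ be a polynomial such that $V_d(x)\notin(-\infty,0]$ for $x\neq0$. If $V_d$ is not real-valued, then $-\Delta+V$ has no basis with parentheses. For homogeneous $V$, it therefore has one if and only if $V$ is real.*

*(c) Let $q$ be a quadratic form on $\mathbb R^{2n}$ with positive definite real part. Then $q^w$ has a basis with parentheses if and only if $\{e,q\}=0$ for some real positive definite quadratic form $e$.*

For $n\geq2$, every elliptic quadratic form is a constant multiple of a form as in (c) [Sj, Lemma 3.1].

*Example 1.* Put $z_j=x_j+i\xi_j$ and $q=|z_1|^2+|z_2|^2+z_1\bar z_2$. Then $\{\operatorname{Re}q,\operatorname{Im}q\}=|z_1|^2-|z_2|^2\not\equiv0$. By a theorem of Pravda-Starov [PS], the resolvent of $q^w$ has no polynomial bound on any ray interior to the range of $q$. Nevertheless $q$ Poisson commutes with $|z|^2$, so $q^w$ has a basis with parentheses.

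*Example 2.* Unbounded trajectories alone are not an obstruction. On $\mathbb T^2$, let $P=D_1^2+(1+i\sin x_1)D_2^2$. The flow of $H_{p_2}$ has unbounded trajectories. On the mode $e^{ikx_2}$, the operator $P$ is a bounded perturbation of $D_1^2$. Its Riesz projection for the disc $|z|<(j+\frac12)^2$ differs from that of $D_1^2$ by $O_k(1/j)$. Summing over $|k|\le N$, with $j=j_N$ growing fast enough, gives a basis with parentheses.

We do not claim that (E) is necessary in general, and we do not treat boundary value problems.

## 3. The proofs of the results

### 3.1. A multiplicative mean on a nilpotent group

Let $\mathfrak f=\bigoplus_{j\geq1}\mathfrak f_j$ be the free real Lie algebra on $Y_1,Y_2$, graded by length. Fix $r\geq2$, and identify $\mathfrak n=\mathfrak f/\bigoplus_{j>r}\mathfrak f_j$ with $\bigoplus_{j\le r}\mathfrak f_j$ as a vector space. Let $G$ be the simply connected group of $\mathfrak n$, in exponential coordinates. Lebesgue measure on $G$ is bi-invariant. We denote by $Y^L$ and $Y^R$ the left and right invariant vector fields, and set
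$$\mathcal L=Y_1^L+iY_2^L.$$

**Lemma 3.1.1.** *There are a bounded open set $\Omega\subset G$ and $\omega\in C_c^\infty(\Omega;\mathbb C)$, with $\int\omega=1$, such that the bilinear form*
$$K(u,v)=\int\omega uv-\int\omega u\int\omega v$$
*vanishes whenever $u,v\in L^2(\Omega)$ and $\mathcal Lu=\mathcal Lv=0$.*

*Proof.* The quotient $N=G_{\mathbb C}/\exp(\mathbb C(Y_1+iY_2))$ is biholomorphic to $\mathbb C^{\dim G-1}$, and $G$ acts on it by biholomorphisms. The natural map $\zeta:G\to N$ satisfies $\zeta(gg')=g\zeta(g')$ and $\mathcal L\zeta=0$. Its differential at the identity is injective, and the image spans the tangent space over $\mathbb C$.

Thus $\zeta$ embeds a bounded neighbourhood $\Omega$ of the identity as a generic submanifold, whose CR functions are the solutions of $\mathcal Lu=0$. This submanifold is of finite type, because $Y_1,Y_2$ generate $\mathfrak n$. We use two theorems about a neighbourhood $U$ of a point in such a submanifold (see also [BER]).

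- There is a smaller neighbourhood on which every continuous CR function on $U$ is a uniform limit of holomorphic polynomials (Baouendi–Treves [BT]).
- There is a non-empty open wedge $\mathcal W$, with edge in $U$, to which every continuous CR function on $U$ extends holomorphically (Tumanov [Tu]).

Averages of left translates of an $L^2$ solution are smooth solutions on a slightly smaller set. By the first theorem, there is therefore a neighbourhood $\Omega'\Subset\Omega$ of the identity on which every solution in $L^2(\Omega)$ is an $L^2$ limit of functions $F\circ\zeta$, with $F$ entire.

Apply the second theorem to some $U\Subset\Omega'$. Every entire $F$ satisfies
$$\sup_{\mathcal W}|F|\le\sup_U|F\circ\zeta|.$$
Otherwise, for some $w\in\mathcal W$, the function $1/(F-F(w))$ would be CR on $U$ and would not extend to $\mathcal W$.

Fix $w_0\in\mathcal W$. By Cauchy's inequalities and the Hahn–Banach theorem, there are $c>0$ and measures $m_\beta$ on $\bar U$, with $\|m_\beta\|\le c^{-|\beta|}$, such that
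$$\frac{\partial^\beta F(w_0)}{\beta!}=\int F\circ\zeta\,dm_\beta$$
for all entire $F$. Expanding the function $F(g\,\cdot)$ around $w_0$ and evaluating at $g^{-1}w_0$ gives, for $g$ near the identity,
$$F(w_0)=\sum_\beta(g^{-1}w_0-w_0)^\beta\int F(\zeta(gg'))\,dm_\beta(g').$$
Choose $\psi\in C_c^\infty(G)$ of integral one, with support so small that $(\operatorname{supp}\psi)\bar U\subset\Omega'$ and $|g^{-1}w_0-w_0|\le c/2$ on it. Put
$$\psi_\beta(g)=\psi(g)(g^{-1}w_0-w_0)^\beta,\qquad\omega=\sum_\beta\psi_\beta*m_\beta.$$
The series converges in $C_c^\infty(\Omega')$, and $\int\omega\,F\circ\zeta=F(w_0)$. Evaluation at $w_0$ is unital and multiplicative, so the lemma follows by approximation. $\square$

**Lemma 3.1.2.** *For every $\eta>0$ there is $C_\eta$ such that, with norms in $L^2(\Omega)$,*
$$|K(u,v)|\le\eta\|u\|\|v\|+C_\eta\big(\|\mathcal Lu\|\|v\|+\|u\|\|\mathcal Lv\|\big).\tag{3.1.1}$$
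*The same statement holds for operator-valued $u,v$, with the operator norm on the left and its supremum over $\Omega$ on the right. Here $u,v,\mathcal Lu,\mathcal Lv$ are assumed bounded and weakly continuous, and $\mathcal L$ acts on matrix coefficients in the sense of distributions.*

*Proof.* We first prove the following assertion:
$$u_j,v_j\rightharpoonup0\ \text{ and }\ \mathcal Lu_j,\mathcal Lv_j\to0\ \text{ in }L^2(\Omega)\quad\Longrightarrow\quad\int\omega u_jv_j\to0.\tag{3.1.2}$$
By the theorem on microlocal defect measures [Gé], [Tar], along a subsequence there is a complex Radon measure $\mu$ on $S^*\Omega$ such that $\int(Wu_j)v_j\to\int w\,d\mu$. This holds for every compactly supported classical operator $W$ of order zero, with principal symbol $w$.

Let $l=l_1+il_2$ be the symbol of $-i\mathcal L$. Since $\mathcal Lu_j\to0$, we have $l\mu=0$. Moreover,
$$\int([\mathcal L,W]u_j)v_j=-\int(Wu_j)\mathcal Lv_j-\int(W\mathcal Lu_j)v_j\to0,$$
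so $\int H_lw\,d\mu=0$.

Let $f$ be smooth, homogeneous of degree one and zero on $\operatorname{supp}\mu$. Taking $w=fw'$, with $w'$ arbitrary of degree $-1$, gives $(H_lf)\mu=0$. The same applies to $\bar f$. Hence $H_{l_1}f$ and $H_{l_2}f$ vanish on $\operatorname{supp}\mu$. Starting from $l_1$ and $l_2$, we see that all their iterated brackets vanish there. These brackets have no common zero on $S^*\Omega$. Thus $\mu=0$, which proves (3.1.2).

If (3.1.1) failed for some $\eta$, there would be unit vectors $u_j,v_j$ with $\mathcal Lu_j,\mathcal Lv_j\to0$ and $|K(u_j,v_j)|\geq\eta$. Let $u,v$ be weak limits along a subsequence. They are solutions, and (3.1.2) applied to $u_j-u$ and $v_j-v$ gives $K(u_j,v_j)\to K(u,v)=0$. This is a contradiction.

In the operator-valued case, let $(e_j)$ be an orthonormal basis and let $f,f'$ be unit vectors. Then
$$(K(u,v)f,f')=\sum_jK(u_j,v_j),\qquad u_j=(ue_j,f'),\quad v_j=(vf,e_j).$$
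Pointwise, $\sum|u_j|^2\le\|u\|^2$ and $\sum|v_j|^2\le\|v\|^2$, and likewise for $\mathcal Lu$ and $\mathcal Lv$. The Cauchy–Schwarz inequality gives the result, with a harmless factor $|\Omega|$. $\square$

### 3.2. From idempotents to orthogonal projections

Fix a level $k\geq1$. Set $r=4k$, $\varepsilon=1/r$ and $\alpha=(1-\varepsilon)/m$. For a large constant $c$, write
$$T=(P+c)^\alpha=A+iB,$$
with $A,B\in\Psi_h^{1-\varepsilon}$ symmetric. A bounded operator commuting with $P$ acts continuously on $\mathcal D$ and commutes there with $T$.

Let $\mathcal B$ be the space of bounded operators all of whose iterated commutators with $A$ and $B$, defined successively as forms on $\mathcal D$, are bounded. The norms of these commutators are its seminorms.

Since $\mathcal D$ is a core for $A$ and for $B$, the space $\mathcal B$ is a $*$-algebra. It is closed under inversion, with $[A,S^{-1}]=-S^{-1}[A,S]S^{-1}$ and the same formula for $B$; see [ABG, Ch. 5–6]. By ellipticity, $H^{j(1-\varepsilon)}$ is the common domain of the words of length at most $j$ in $A$ and $B$. By duality and interpolation, elements of $\mathcal B$ are therefore bounded on every $H^s$, with norms controlled by the seminorms.

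Let $\pi_t$ be the Lie algebra homomorphism on $\mathfrak f$ defined by $\pi_tY_1=itA$ and $\pi_tY_2=itB$. On $\mathfrak f_j$ it equals $t^j\pi_1$ and takes skew-symmetric values in $\Psi^{1-j\varepsilon}$. For $g\in G$, define the unitary operator
$$U_t(g)=e^{\pi_tg}.$$

**Lemma 3.2.1.** *For $j=1,2$ and $0<t\le1$, we have on $\mathcal D$*
$$Y_j^LU_t=U_t(\pi_tY_j+tR_j),\qquad Y_j^RU_t=(\pi_tY_j+tR_j')U_t.$$
*The functions $R_j,R_j':G\to\mathcal B$ are smooth. They are bounded on compact sets, together with all their derivatives, uniformly in $t$.*

*Proof.* By (P2), $U_t(g)f$ is a smooth $\mathcal D$-valued function of $g$ for $f\in\mathcal D$. The formulas of Duhamel and Taylor give, for a direction $y$ and any $N\geq r$,
$$U_t^{-1}\partial_yU_t=\pi_t\Big(\sum_{i<N}\frac{(-\operatorname{ad}g)^i}{(i+1)!}y\Big)+\int_0^1\frac{(1-\sigma)^N}{N!}U_t(-\sigma g)\,\pi_t\big((-\operatorname{ad}g)^Ny\big)\,U_t(\sigma g)\,d\sigma,$$
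with brackets computed in $\mathfrak f$. Take $y=Y_j^L(g)$, which is a polynomial in $g$.

By the formula for the differential of the exponential map, the part of length at most $r$ in the sum is $Y_j$. The rest of the sum contributes $t$ times a polynomial in $(t,g)$ with coefficients in $\Psi^0\subset\mathcal B$. The integral is $O(t)$ from $H^s$ to $H^{s-1+(N+1)\varepsilon}$, for all $s$. Each derivative in $g$, and each commutator with $A$ or $B$, costs at most one order. Since $N$ is arbitrary, the first formula follows. The second is proved in the same way. $\square$

The next proposition is our substitute for Fuglede's theorem.

**Proposition 3.2.1.** *Fix $C_0\geq1$. To each idempotent $\Pi$ commuting with $P$, with $\|\Pi\|\le C_0$, one can associate an orthogonal projection $E(\Pi)$ such that:*

*(i) the $E(\Pi)$ form a bounded subset of $\mathcal B$;*

*(ii) $E(\Pi)$ has the same rank and the same corank as $\Pi$, finite or infinite;*

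*(iii) if $\Pi_N\to I$ strongly, then $E(\Pi_N)\to I$ strongly.*

*Proof.* Put
$$u_t=U_t\Pi U_t^{-1},\qquad S_t=\int\omega(g)u_t(g)\,dg.$$
Since $\pi_tY_1+i\pi_tY_2=itT$ commutes with $\Pi$, Lemma 3.2.1 gives
$$\mathcal Lu_t=tU_t[R_1+iR_2,\Pi]U_t^{-1}.$$
This identity holds on $\mathcal D$, hence for all matrix coefficients in the sense of distributions. We have $u_t^2=u_t$, so Lemma 3.1.2 yields
$$\|S_t-S_t^2\|=\|K(u_t,u_t)\|\le(\eta+C'_\eta t)C_0^2.$$
Choose first $\eta$, then $t_0$, so that the right side is at most $1/8$ for $t\le t_0$. These choices do not depend on $\Pi$.

On the circle $|z-1|=1/2$ we have $|z^2-z|\geq1/4$, and
$$(z-S_t)(z-1+S_t)=z^2-z+S_t-S_t^2.$$
Thus $(z-S_t)^{-1}$ is uniformly bounded on this circle. Define the idempotent
$$\Pi_t'=\frac1{2\pi i}\oint(z-S_t)^{-1}dz,$$
and let $E(\Pi)$ be the orthogonal projection onto the range of $\Pi'=\Pi'_{t_0}$.

*(i)* By Lemma 3.2.1,
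$$[iA,u_t]=t^{-1}Y_1^Ru_t-[R_1',u_t],$$
and similarly for $B$. Consider integrals $\int\psi\,Ru_{t_0}R'\,dg$, where $\psi\in C_c^\infty(G)$ and $R,R':G\to\mathcal B$ are smooth and independent of $\Pi$. By integration by parts, the commutator of such an integral with $A$ or $B$ is a sum of integrals of the same kind. Hence the $S_{t_0}$ form a bounded subset of $\mathcal B$. So do their resolvents on the circle, and the $\Pi'$. We conclude with the Kerzman–Stein formula
$$E(\Pi)=\Pi'(I+\Pi'-\Pi'^*)^{-1},$$
in which the inverse has norm at most one.

*(ii)* Let $\delta_t$ act on $\mathfrak f_j$ as multiplication by $t^j$. Then $u_t=u_1\circ\delta_t$, so $S_t$ is the integral of $u_1$ against a dilate of $\omega$. Therefore $S_t$ and $\Pi_t'$ are norm continuous on $(0,t_0]$. The rank and corank of $\Pi'_t$ are consequently constant.

As $t\to0$, we have $S_t\to\Pi$ and $\Pi_t'\to\Pi$ strongly. Thus the rank and corank of $\Pi$ are at most those of $\Pi'$. If either is finite for $\Pi$, the convergence holds in norm, which gives equality.

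*(iii)* If $\Pi_N\to I$ strongly, the same holds for the corresponding $S_{t_0}$, by dominated convergence, and then for the corresponding $\Pi'$. Finally, $\|(I-E(\Pi))f\|\le\|(I-\Pi')f\|$. $\square$

### 3.3. Quantization of bracket functions

Let $\mathcal N^\mu$ be the space of sequences $S=(S_N)$ of operators on $\mathcal D$ with the following property. The operator $S_N$, and each of its iterated commutators with $A$ and $B$, is bounded from $H^s$ to $H^{s-\mu}$, for every $s$, uniformly in $N$.

We have $\mathcal N^\mu\mathcal N^{\mu'}\subset\mathcal N^{\mu+\mu'}$. The space $\mathcal N^\mu$ contains $\Psi^\mu$ as constant sequences, and $\mathcal N^0$ consists of the bounded sequences in $\mathcal B$. We call $W\in\Psi_h^\nu$ *slow of order* $\nu$ if
$$[W,\mathcal N^\mu]\subset\mathcal N^{\mu+\nu-2/3}\quad\text{for all }\mu.$$
Products of slow operators are slow, and their orders add.

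**Lemma 3.3.1.** *Every homogeneous bracket function of level $k$ and degree $\nu$ is the principal symbol of a symmetric slow operator of order $\nu$.*

*Proof.* The map $z\mapsto z^\alpha$ is a diffeomorphism of the slit plane onto a sector. The Hamilton fields of $\operatorname{Re}p^\alpha,\operatorname{Im}p^\alpha$ and those of $p_1,p_2$ are therefore combinations of each other, with coefficients smooth in $p$. By induction, $p$ and $p^\alpha$ have the same bracket functions of each level. We use (2.1.2) for $p^\alpha$.

For $|I|\le k$, the bracket $(p^\alpha)_I$ is the principal symbol of a symmetric operator $T_I$, which is a scalar multiple of an iterated commutator of $A$ and $B$. By the Jacobi identity, $[T_I,\mathcal N^\mu]\subset\mathcal N^\mu$. Its order is $\nu_I=1-|I|\varepsilon\geq3/4$, so $T_I$ is slow.

Let $L=I+A^2+B^2$, of order $\ell=2-2\varepsilon$. Then $[L,\mathcal N^\mu]\subset\mathcal N^{\mu+\ell/2}$, so $L$ is slow. By the spectral theorem and the inclusions $[A,L],[B,L]\in\Psi^\ell$,
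$$(L+\tau)^{-1}=O\big((1+\tau)^{\theta-1}\big)\ \text{ in }\mathcal N^{-\theta\ell},\qquad0\le\theta\le1,\quad\tau\geq0.$$
For $0<\sigma<1$ and $S\in\mathcal N^\mu$,
$$[L^{-\sigma},S]=-\frac{\sin\pi\sigma}\pi\int_0^\infty\tau^{-\sigma}(L+\tau)^{-1}[L,S](L+\tau)^{-1}d\tau.$$
The integral converges in $\mathcal N^{\mu+\ell/2-2\theta\ell}$ whenever $2\theta<1+\sigma$. Since $\ell/2>2/3$, the operator $L^{-\sigma}$ is slow. Taking products, all real powers of $\Lambda=L^{1/\ell}$ are slow. Note that $\Lambda\geq I$ and that $\Lambda$ has principal symbol $\lambda$.

The operators $Q_I=\Lambda^{-\nu_I/2}T_I\Lambda^{-\nu_I/2}$ are thus selfadjoint and slow of order zero. We use the identity
$$[e^{i\tau\cdot Q},S]=i\int_0^1e^{i\sigma\tau\cdot Q}[\tau\cdot Q,S]e^{i(1-\sigma)\tau\cdot Q}d\sigma.$$
Applied repeatedly with $S=A,B$, it shows that $e^{i\tau\cdot Q}$ grows at most polynomially in $\mathcal B$. Applied with $S\in\mathcal N^\mu$, it then shows that the operator $F(Q)$ of (P4) is slow. The required operator is $\Lambda^{\nu/2}F(Q)\Lambda^{\nu/2}$. $\square$

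### 3.4. Case of an operator with an escape cone

**Lemma 3.4.1.** *Assume (E). There are $s,c>0$, a bracket function $z\geq0$ of degree zero with $z\not\equiv0$, and finitely many homogeneous bracket functions $a_l,b_l$ with $\deg a_l+\deg b_l=2s+1$, such that*
$$z^2\sum_l\{a_l,b_l\}\geq cz^2\lambda^{2s},\qquad\sum_lb_l\{a_l,z\}\geq0.\tag{3.4.1}$$
*If $\phi\equiv1$, one can take $z\equiv1$.*

*Proof.* Let $\vartheta\in C^\infty(\mathbb R)$ be positive on $(0,\infty)$ and zero elsewhere. For $a\in\mathfrak g$, put
$$\psi_a=\vartheta(H_a\rho)\big(\vartheta(\phi)+\vartheta(H_a\phi)\big).$$
By (E), finitely many of the sets $\{\psi_a>0\}$ cover $\Sigma\cap\{\phi\geq0\}$. Write the corresponding finite sum $\sum\psi_aH_a$ as $\sum c_IH_{p_I}$. Replace each $c_I$ by the homogeneous bracket function of degree $1-\deg p_I$ that agrees with it on $\Sigma$.

The resulting vector field $W$ commutes with the dilations. It satisfies $W\rho>0$ on $\{\phi\geq0\}$ and $W\phi>0$ on $\{\phi=0\}$. Take for $(a_l,b_l)$ the pairs $(p_I,\rho^Nc_I)$, so that $2s=N\deg\rho$. Then
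$$\sum_l\{a_l,b_l\}=\rho^{N-1}\Big(N\,W\rho+\rho\sum_I\{p_I,c_I\}\Big),$$
which is positive on $\{\phi\geq0\}$ for a large integer $N$.

For some small $\eta>0$, we have $W\phi>0$ on $\{0\le\phi\le\eta\}$ and $\eta<\max\phi$. Set $z=\chi(\phi)$, where $\chi$ is smooth and non-decreasing, zero on $(-\infty,0]$ and one on $[\eta,\infty)$. $\square$

We now take $k$ at least as large as the levels of $z,a_l,b_l$. Lemma 3.3.1 provides symmetric slow operators $Z,F_l,G_l$ with these principal symbols. If $z\equiv1$, we take $Z=I$.

**Proposition 3.4.1.** *There is an integer $J$ such that every sequence $E=(E_N)\in\mathcal N^0$ of finite rank orthogonal projections satisfies*
$$\sup_N\|Z^JE_N\|_{HS}<\infty.$$

*Proof.* We omit the index $N$; all constants are independent of it. The range of $E$ lies in $\mathcal D$, since $E$ has finite rank and preserves this dense subspace. Let $\delta=\gamma/3$. Choose $J\geq2$ so large that $\Lambda^{s-J\delta}$ is Hilbert–Schmidt, and set
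$$n_j=\|\Lambda^{s-j\delta}Z^{J-j}E\|_{HS},\qquad0\le j\le J.$$
These numbers are finite, and $n_J\le C$. It suffices to bound $n_0$.

*Step 1: interpolation.* For $1\le j<J$ and $S=\Lambda^{2s-2j\delta}$, we have
$$Z^{J-j}SZ^{J-j}=Z^{J-j+1}SZ^{J-j-1}+Z^{J-j}[S,Z]Z^{J-j-1}.$$
Hence $n_j^2\le n_{j-1}n_{j+1}+Cn_jn_{j+1}$. It follows that $n_j\le\eta n_{j-1}+C_\eta n_{j+1}$ for every $\eta>0$. Descending induction gives $n_j\le\eta n_{j-1}+C_\eta$, and therefore
$$n_j\le\eta n_0+C_\eta,\qquad1\le j\le J.\tag{3.4.2}$$

*Step 2: error terms.* Let $\mathcal I_j$ be the span of the products consisting of $2J-j$ factors $Z$ and of further factors in spaces $\mathcal N^{\mu_i}$, with $\sum\mu_i\le2s-j\delta$. The factors may come in any order. Put $\mathcal I=\mathcal I_1+\dots+\mathcal I_{2J}$.

Since $Z$ is slow, moving one factor $Z$ past another factor changes such a product by an element of $\mathcal I_{j+1}$. Every element of $\mathcal I$ is therefore a sum of terms
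$$Z^{J-a}SZ^{J-b},\qquad0\le a,b\le J,\quad a+b\geq1,\quad S\in\mathcal N^{2s-(a+b)\delta}.$$
The trace of such a term, compressed by $E$, is $O(n_an_b)$. By (3.4.2),
$$|\operatorname{tr}(ERE)|\le\eta n_0^2+C_{\eta,R}\qquad\text{for }R\in\mathcal I.\tag{3.4.3}$$

*Step 3: a lower bound.* Let $\tilde G_l=Z^JG_lZ^J$ and $\mathcal C=\sum_li[F_l,\tilde G_l]$. By Leibniz' rule, $\mathcal C=Z^{J-1}RZ^{J-1}$ modulo $\mathcal I_2$, where
$$R=\sum_l\Big(Z\,i[F_l,G_l]\,Z+J\,i[F_l,Z]\,G_lZ+J\,ZG_l\,i[F_l,Z]\Big)\in\Psi_h^{2s}.$$
By (3.4.1), the principal symbol of $R$ is
$$z^2\sum_l\{a_l,b_l\}+2Jz\sum_lb_l\{a_l,z\}\geq cz^2\lambda^{2s}.$$
Apply (P1) to $R-cZ\Lambda^{2s}Z$, and then use (3.4.2) and (3.4.3). We obtain
$$\operatorname{tr}(E\mathcal CE)\geq cn_0^2-Cn_1^2-\eta n_0^2-C_\eta\geq\tfrac c2n_0^2-C.\tag{3.4.4}$$

*Step 4: an upper bound.* For any operators $F,G$ on $\mathcal D$,
$$E[F,G]E=[EFE,EGE]-E\big[[F,E],[G,E]\big]E.$$
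The first term on the right has trace zero, because $E$ has finite rank.

Take $F=F_l$ and $G=\tilde G_l$. Since $F_l$, $G_l$ and $Z$ are slow, the double commutator is a sum of products with at least $2J-1$ factors $Z$. Their total order is at most
$$2s+1-\tfrac43\le2s-\delta.$$
The double commutator thus belongs to $\mathcal I_1$. By (3.4.3), $|\operatorname{tr}(E\mathcal CE)|\le\frac c4n_0^2+C$. Together with (3.4.4), this bounds $n_0$. $\square$

*Proof of Theorem 2.2.2.* Suppose that finite rank idempotents $\Pi_N$ commute with $P$ and converge strongly to $I$. They are uniformly bounded. Proposition 3.2.1 gives finite rank orthogonal projections $E_N\to I$, with $(E_N)\in\mathcal N^0$. By Proposition 3.4.1 and Fatou's lemma, $Z^J$ is Hilbert–Schmidt. This is impossible, because an operator of order zero with non-zero homogeneous principal symbol is not compact. $\square$

### 3.5. Case of a generic operator

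*Proof of Theorem 2.2.1 (i).* Under (G), the $dp_I$ span the cotangent space of $\mathbb X$ at every point, since $d\lambda$ is a combination of $dp_1$ and $dp_2$. Hence (E) holds with $\phi=1$ and $\rho=\lambda$. Choose $k$ large enough both for (G) and for Section 3.4.

By (G), every real smooth homogeneous function is a bracket function of level $k$. By Lemma 3.3.1, every $W\in\Psi_h^\nu$ is the sum of a slow operator and an element of $\Psi^{\nu-1}$. Thus $W$ is itself slow. This applies in particular to multiplication operators and to vector fields.

Let $\Pi$ be a bounded idempotent commuting with $P$, and let $E=E(\Pi)\in\mathcal B$. For a cutoff $\chi$ supported in a chart,
$$\operatorname{ad}_x^\beta\operatorname{ad}_D^{\beta'}(\chi E\chi):H^\sigma\to H^{\sigma+2|\beta|/3-|\beta'|/3}$$
is bounded for all $\beta,\beta',\sigma$. By Beals' theorem [Be], these bounds characterize the class $\Psi^0_{2/3,1/3}$.

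If $\chi,\chi'$ have disjoint supports, choose $f$ equal to $1$ on the first support and to $0$ on the second. Then $\chi E\chi'=\chi(\operatorname{ad}_f^jE)\chi'$ for all $j$, so this operator is smoothing. Therefore $E\in\Psi^0_{2/3,1/3}(M)$.

Since $E^2=E$, a scalar principal symbol $e$ of $E$ satisfies $e^2-e\in S^{-1/3}_{2/3,1/3}$. For large $R$, the set $\{|\xi|\geq R\}$ is connected, so on this set $e$ stays close to $0$ or stays close to $1$. Dividing $e^2-e$ by $e-1$ or by $e$, we find that $e$ or $1-e$ has order $-1/3$. Thus $E$ or $I-E$ is compact, and so has finite rank. By Proposition 3.2.1 (ii), the same holds for $\Pi$ or $I-\Pi$.

If no bound $N_0$ existed, there would consequently be a bounded sequence of finite rank idempotents $\Pi_N$, commuting with $P$, whose ranks tend to infinity. But
$$\operatorname{rank}\Pi_N=\|E(\Pi_N)\|_{HS}^2,$$
and this is bounded by Proposition 3.4.1 with $Z=I$. $\square$

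*Proof of Theorem 2.2.1 (ii).* Condition (G) says that the map $y$ of (2.1.2) embeds the compact manifold $S^*M$. It is therefore open.

To prove density, let $\mathcal O$ be the disjoint union of two manifolds of dimension $4n$: the pairs $(X,X')$ of distinct points of $\mathbb X$, and the non-zero tangent vectors $(X,v)$. For a function $f$ and $o\in\mathcal O$, write $f[o]=f(X)-f(X')$ or $f[o]=df(X)v$ respectively. Call $(p,o)$ *bad* if $p_I[o]=0$ for all $I$.

If $p$ has no bad point, it satisfies (G). Indeed, by compactness finitely many brackets immerse $\Sigma$, and so separate nearby points. Finitely many more separate the remaining pairs.

Let $f_j=H_p^j\bar p$, which is a complex combination of the $p_I$. We claim that for each bad $(p,o)$ and each odd $j\geq3$, there is a symbol $h_j$ of order $m$ with the following property. The first variation of $f_i[o]$ in the direction $h_j$ vanishes for $i<j$ and does not vanish for $i=j$.

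Use coordinates in which $X=(0,\xi_0)$. Put $u=\partial_\xi p$, which is non-zero by Euler's identity. Choose a real linear form $l$ with $l(u(X))\neq0$. Let $g(\xi)$ be a homogeneous polynomial of degree $m$, and let $h=l(x)^jg(\xi)/j!$, cut off near $x=0$.

The function $f_i$ contains at most $i$ derivatives in $x$ of the symbol, so its variation over $x=0$ vanishes for $i<j$. In $f_j$, only the terms in which all $j$ of these derivatives fall on $h$ or on $\bar h$ contribute. The variation of $f_j(0,\xi)$ is thus
$$\mathcal V(\xi)=l(u)^{j-1}\big(l(u)\overline{g(\xi)}-\overline{l(u)}\,g(\xi)\big).$$
It is non-zero at $\xi_0$ if $g(\xi_0)=il(u(X))$. We impose this value in the first four of the following cases.

1. If $o=(X,X')$ and the base points differ, we cut off $h$ away from the base point of $X'$.
2. If $X'=(0,\xi')$ with $\xi'$ not proportional to $\xi_0$, we also require $g(\xi')=0$.
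3. If $\xi'$ is proportional to $\xi_0$, then $p(X)=p(X')$ forces $\xi'=-\xi_0$. The polynomial $f_j$ has odd degree $(j+1)(m-1)+1$ in $\xi$, so $f_j[o]=2f_j(X)$.
4. If $o=(X,v)$ with $v_x\neq0$, we also choose $l(v_x)\neq0$, and use $l(x)^{j+1}g(\xi)/(j+1)!$ in place of $h$. The variation of $f_j[o]$ is then $l(v_x)\mathcal V(\xi_0)$.
5. If $v_x=0$, then $dp(X)v=0$ shows that $v_\xi$ is not proportional to $\xi_0$. We choose $g(\xi_0)=0$ and $dg(\xi_0)v_\xi=il(u(X))$, so that $d\mathcal V(\xi_0)v_\xi\ne0$.

This proves the claim. Take $4n+1$ values of $j$, and for each of them select the real or the imaginary part of $f_j[o]$, so that its variation is non-zero. For the family $p+\sum\sigma_jh_j$, these functions have a triangular invertible Jacobian with respect to $\sigma\in\mathbb R^{4n+1}$. It remains invertible on a neighbourhood $\mathcal U_0\times O_0$ of $(p,o)$, with $\mathcal U_0$ open and $O_0$ compact.

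Fix $p'\in\mathcal U_0$. The pairs $(\sigma,o')$, with $\sigma$ small and $o'\in O_0$, for which $(p'+\sum\sigma_jh_j,o')$ is bad lie in a manifold of dimension $4n$. Their projection to $\mathbb R^{4n+1}$ has measure zero. Hence the symbols in $\mathcal U_0$ having a bad point in $O_0$ form a relatively closed set with empty interior. Countably many such neighbourhoods cover all bad pairs, and Baire's theorem gives the density. $\square$

### 3.6. The three families

*Proof of Theorem 2.2.3 (a).* If $\arg w$ is constant, each operator is a multiple of an operator that is selfadjoint for an equivalent scalar product.

Suppose that $\theta=\arg w$ is not constant. After a conformal change of the metric, $p=e^{i\theta}|\xi|^2$. The following are bracket functions:
$$\rho=|\xi|,\quad\theta,\quad b=\tfrac12\{\rho^2,\theta\}=\langle\xi,d\theta\rangle,\quad f=\{b,\theta\}=|d\theta|^2,\quad b'=\tfrac12\{\rho^2,f\}.$$
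At a given point, the Hamilton field of any bracket function agrees with that of an element of $\mathfrak g$. We may therefore use such fields to check (E).

Choose $c>0$ such that $c^2<\max f$ is a regular value of $f$, and put $\phi=b/\rho-c$. This function is positive somewhere. On $\{\phi\geq0\}$,
$$H_{-\theta}\rho=b/\rho\geq c,\qquad H_{-\theta}\phi=(f-b^2/\rho^2)/\rho\geq0.$$
At a point where $\phi=0$, the second inequality is strict unless $\xi$ is a positive multiple of $d\theta$ and $f=c^2$. In that case the general inequality $\phi\le\sqrt f-c$ is an equality at the point, so $d\phi=d\sqrt f$ there. Hence $H_{b'}\phi=|df|^2/(2c)>0$, and the Hamiltonian $-\theta+\eta b'$ works for small $\eta>0$. Thus (E) holds. $\square$

*Proof of Theorem 2.2.3 (b).* For real $V$ the operator is selfadjoint. Otherwise write $V_d=V'+iV''$, with $V''\not\equiv0$. Since $p$ and $\bar p$ have the same bracket functions, we may assume when checking (E) that $V''$ is positive somewhere.

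By Sard's theorem, choose a regular value $c$ of $V'/V''$ on $\{V''>0\}$, larger than its infimum. Let $\theta_0\in(0,\pi)$ satisfy $\cot\theta_0=c$, and set
$$\phi=\arg p-\theta_0,\qquad\rho=p_2=V''.$$
Then $\phi$ is positive at some point with $\xi=0$, and $\rho>0$ on $\{\phi\geq0\}$. For $b=\{p_1,p_2\}$, Euler's identity gives $H_b\rho=2|\nabla V''|^2>0$ on this cone.

Let $\phi(X_0)=0$. There $d\phi$ is a positive multiple of $c\,dp_2-dp_1$. Suppose that the linear forms $a\mapsto H_ap_2(X_0)$ and $a\mapsto H_a(cp_2-p_1)(X_0)$ on $\mathfrak g$ are never both positive. The first is non-zero, so the second equals $-\tau$ times the first, for some $\tau\geq0$.

The function $f=p_1-(c+\tau)p_2$ then satisfies $\{f,a\}(X_0)=0$ for all $a\in\mathfrak g$. In particular, $H_f^jp(X_0)=0$ for all $j\geq1$. By analyticity, $p$ is constant along the trajectory of $H_f$ through $X_0$, which therefore stays in a compact set.

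Write $f=|\xi|^2+W(x)$, where $W=V'-(c+\tau)V''$. Along the trajectory, $f=-\tau p_2(X_0)$, and
$$H_f(x\cdot\xi)=2|\xi|^2-x\cdot\nabla W=(d+2)|\xi|^2+\tau\,d\,p_2(X_0)\geq0.$$
Thus $x\cdot\xi$ is bounded and monotone, so it is constant on the limit set of the trajectory. This set is non-empty and invariant. It follows that $\tau=0$ and that $\xi=0$ on the limit set. By invariance, $\nabla W=0$ there. On the same set, $W=f=0$ and $V''=p_2(X_0)>0$. Hence $c$ is a critical value of $V'/V''$, contrary to its choice. Thus (E) holds. $\square$

*Proof of Theorem 2.2.3 (c).* If $\{e,q\}=0$, then $[e^w,q^w]=0$. The finite-dimensional eigenspaces of $e^w$ then give an orthogonal basis with parentheses.

For the converse, note that $\mathfrak g$ consists of quadratic forms and acts faithfully on $\mathbb R^{2n}$ by Hamilton fields. Any invariant subspace is symplectic, because the symplectic pairing of $X$ with $H_{\operatorname{Re}q}(X)$ is $\pm2\operatorname{Re}q(X)$. Its symplectic orthogonal is therefore an invariant complement. The action is completely reducible, so $\mathfrak g=\mathfrak z\oplus\mathfrak s$, with $\mathfrak z$ central and $\mathfrak s$ semisimple.

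If $\mathfrak s$ is zero or of compact type, it generates a compact group, by Weyl's theorem. The average $e$ of $\operatorname{Re}q$ over this group is positive definite and Poisson commutes with $\mathfrak s$ and with $\mathfrak z$. Hence $\{e,q\}=0$.

Otherwise, a Cartan decomposition provides $a\in\mathfrak s$ such that $H_a$ is diagonalizable on $\mathfrak g$, with real eigenvalues $\mu_j$, at least one of which is positive. Let $(f_j)$ be a corresponding basis of $\mathfrak g$, and put
$$\rho=\sum f_j^2,\qquad\psi=\rho^{-1}\sum\mu_jf_j^2.$$
We have $\rho>0$ on $\mathbb X$, since $\operatorname{Re}q\in\mathfrak g$. A direct computation gives
$$H_a\rho=2\psi\rho,\qquad H_a\psi=2\rho^{-1}\sum(\mu_j-\psi)^2f_j^2.$$
Choose $c>0$ smaller than all positive $\mu_j$, and let $\phi=\psi-c$. Along a generic trajectory of $H_a$, the function $\psi$ tends to $\max\mu_j$, so $\phi$ is positive somewhere. Moreover, $H_a\rho>0$ on $\{\phi\geq0\}$ and $H_a\phi>0$ on $\{\phi=0\}$. Thus (E) holds, and $q^w$ has no basis with parentheses. $\square$
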